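\documentclass[10pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Tr}{\mathcal T}
\newcommand{\dist}{\mathsf d}
\newcommand{\ee}{\mathfrak e}
\newcommand{\dd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Uniform $L^p$ bounds for the BGK model]{Large data problem of BGK model: $L^p$ bounds uniform in time and in the Knudsen number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large solutions of the Bhatnagar--Gross--Krook (BGK) model are controlled, uniformly in time and in the Knudsen number, by their mass, energy and entropy. We prove a further estimate of this kind. If the velocity has more components than the position, then for all $p>1$ close to $1$ the integral of $F^p$ never exceeds $1+C(p-1)^2$ times its initial value. This covers two-dimensional flows of a monatomic gas and three-dimensional flows of a polyatomic gas. Neither the amplitude nor the entropy is assumed small, and no quantitative bound on the macroscopic fields is used. The key step is a nonlinear Korn-type inequality at the scale of the local mean free path. Three hydrodynamic results follow: the local entropy inequality passes to the limit for all time, the acoustic limit holds with no relation between the size of the fluctuation and the Knudsen number, and the compressible Euler limit holds with an almost optimal rate and with no assumption on large velocities.
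\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{BGK model}
The BGK model \cite{BGK} replaces the collision integral of the Boltzmann equation by a relaxation toward local equilibrium. We study it in the form
\begin{equation}\label{BGK}
\partial_tF+\bar v\cdot\nabla_xF=\nu(\M(F)-F),\qquad F|_{t=0}=F_0,\qquad (t,x,v)\in\R^+\times\T^d\times\R^n,
\end{equation}
where $\bar v\in\R^d$ consists of the first $d$ components of $v$. The local Maxwellian and the macroscopic fields are
\[
\M(F)=\frac{\rho}{(2\pi T)^{n/2}}e^{-\frac{|v-U|^2}{2T}},\qquad
(\rho,\ \rho U,\ \rho|U|^2+n\rho T)=\int_{\R^n}(1,v,|v|^2)F\,dv .
\]
Throughout the paper
\begin{equation}\label{hyp}
1\le d<n,\qquad 1\le\eps\,\nu(t,x)\le\Lambda ,
\end{equation}
where $\eps\in(0,1]$ is the Knudsen number. The collision frequency is otherwise an arbitrary measurable function, and it may depend on $F$. The classical choice is $\nu=1/\eps$.

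For $n=3$ and $d\le2$, equation \eqref{BGK} is the usual monatomic model for flows that are independent of one coordinate. For $d=3$, $n=3+k$, and $F$ radial in the last $k$ variables, it is the model for a polyatomic gas with $k$ internal degrees of freedom (see \cite{ALPP}). A diatomic gas has $n=5$.

Mass, momentum and energy are conserved, and the local H-theorem reads
\begin{equation}\label{Hthm}
\partial_t\int F\log F\,dv+\nabla_x\cdot\int\bar vF\log F\,dv=-\nu D,\qquad
D=\int(F-\M(F))\log\frac F{\M(F)}\,dv\ge0 .
\end{equation}
For constant $\nu$, Perthame \cite{Perthame} built global weak solutions from these bounds. Perthame and Pulvirenti \cite{PP} obtained unique global solutions in weighted $L^\infty$ spaces, and an $L^p$ theory was given in \cite{ZH}. The norms propagated in \cite{PP,ZH} are allowed to grow like $e^{Ct/\eps}$. Such bounds carry no information when $t\to\infty$ or $\eps\to0$.

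Bounds uniform in time are available near a global Maxwellian \cite{Yun}. Bae, Ko, Lee and Yun \cite{BKLY} reached data of large amplitude, for $\nu=\rho^aT^b$, at the price of a small relative entropy. Their work is the BGK counterpart of \cite{DHWY}. Lee \cite{Lee} recently removed the smallness for $\nu=1$, assuming instead that the density of the solution stays bounded for all time. In the same spirit, the theory of Desvillettes and Villani \cite{DV} for the Boltzmann equation takes uniform bounds as a hypothesis.

The lack of uniform bounds also blocks the inviscid hydrodynamic limits. The compressible Euler limit is classical for smooth solutions built by expansion \cite{Caflisch}. The relative entropy method should apply to general solutions, but it meets a cubic velocity moment that energy and entropy do not control; see \cite{SR}. It has been carried out for isentropic relaxation models \cite{BV}. For the full BGK model, Alves \cite{Alves} carried it out assuming that the solutions have uniformly bounded sixth moments and uniformly bounded $U$, $T$ and $1/T$. A similar obstruction appears in the acoustic limit. For general solutions of the Boltzmann equation, that limit is proved in \cite{BGL,GL,JLM} only for fluctuations of size at most $\sqrt\eps$. The full range is reached in \cite{GJJ} for solutions given by a Hilbert expansion.

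In this paper we prove a uniform a priori bound that is stronger than $L\log L$ and holds for all data. We then show that it removes these obstructions for \eqref{BGK}.

\subsection{Main theorem and scheme of proof}
We use the following notation.
\begin{itemize}
\item $\av v=(1+|v|^2)^{1/2}$, $\|F\|_{L^{\infty,q}_{x,v}}=\|\av v^qF\|_{L^\infty_{x,v}}$, and $\M=\M(F)$.
\item $\hat v=(1,\bar v)$ and $\Tr=\partial_t+\bar v\cdot\nabla_x$.
\item $S=\frac n2\log(2\pi T)-\log\rho+\frac n2$ is the specific entropy, so that $\int\hat v\,\M\log\M\,dv=-\rho S\,(1,\bar U)$.
\item $\Phi(F|G)=F\log(F/G)-F+G$, and $\E(F|G)=\iint\Phi(F|G)\,dvdx$ is the relative entropy.
\end{itemize}
By a \emph{solution} we mean a nonnegative global mild solution of \eqref{BGK} such that, for some $q>n+3$ and every finite $t_1$,
\begin{equation}\label{class}
\sup_{t\le t_1}\|F(t)\|_{L^{\infty,q}_{x,v}}<\infty,\qquad \inf_{[0,t_1]\times\T^d}\rho>0 .
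\end{equation}
These conditions only serve to justify the computations. \emph{No constant below depends on the quantities in \eqref{class}.} For $\nu=1/\eps$, a unique solution exists whenever $F_0\in L^{\infty,q}_{x,v}$ and $F_0\ge\varphi_0(v)\ge0$ with $\int\varphi_0\,dv>0$. This is the theorem of \cite{PP}, applied on $\T^n$ to data independent of the last $n-d$ coordinates.

\begin{theorem}\label{main}
Assume \eqref{hyp}. There are $\lambda_0\in(0,\frac12]$ and $C>0$, depending only on $n$ and $\Lambda$, with the following property. For $p=1+\lambda$ with $0<\lambda\le\lambda_0$, every solution of \eqref{BGK} satisfies
\begin{equation}\label{Lp}
\sup_{t\ge0}\iint F(t)^p\,dvdx\le(1+C\lambda^2)\iint F_0^p\,dvdx .
\end{equation}
In particular $\displaystyle\sup_{t\ge0}\int\rho\,e^{-\lambda S}dx\le C\iint F_0^p\,dvdx$.
\end{theorem}

Letting $\lambda\to0$ in \eqref{Lp} gives back the H-theorem. The second bound says that the mass of gas with entropy below $-\ell$ is exponentially small in $\ell$, for all time. It is a kinetic substitute for the minimum entropy principle of gas dynamics \cite{Tadmor}. The quantities $\rho e^{-\lambda S}$ are Harten's entropies of the Euler system \cite{Harten}, and they are not compatible with heat conduction \cite{HFM}. So one should not expect them to be monotone along a kinetic flow. Theorem \ref{main} says that their total growth is nevertheless bounded.

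In the next three theorems we fix $p=1+\lambda$ as above and $t_1<\infty$, and we put $N_0=\iint F_0^p\,dvdx$. The first one holds for arbitrary data, so it remains valid after shocks have formed.

\begin{theorem}[Entropy inequality for all time]\label{alltime}
Let $F^\eps$ be solutions with $N_0+\iint\av v^2F^\eps_0\,dvdx$ bounded uniformly in $\eps$. Then $\rho^\eps S^\eps$ and $\rho^\eps S^\eps\bar U^\eps$ are equi-integrable on $[0,t_1]\times\T^d$, and
\[
\partial_t(\rho^\eps S^\eps)+\nabla_x\cdot(\rho^\eps S^\eps\bar U^\eps)\ge\operatorname{div}_{t,x}\mathcal R^\eps,\qquad
\|\mathcal R^\eps\|_{L^1([0,t_1]\times\T^d)}\le C\eps^{1/8}\log(e/\eps).
\]
\end{theorem}

Thus every Young measure generated as $\eps\to0$ satisfies the local entropy inequality with no concentration defect. For the role of this inequality in the measure-valued theory of the Euler system, see \cite{BF}.

\begin{theorem}[Acoustic limit]\label{acoustic}
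Let $\mu=(2\pi)^{-n/2}e^{-|v|^2/2}$, and let $F$ be a solution with $\E(F_0|\mu)\le\delta^2$, where $0<\delta\le1$. Define
\[
\mathbf g=(a,b,\pi_1)=\frac1\delta\int\Big(1,v,\frac{|v|^2}n\Big)(F-\mu)\,dv .
\]
Let $\mathbf g_{ac}$ be the solution, with initial value $\mathbf g(0)$, of the acoustic system
\[
\partial_ta+\nabla_x\cdot\bar b=0,\qquad\partial_tb+(\nabla_x\pi_1,0)=0,\qquad\partial_t\pi_1+\tfrac{n+2}n\nabla_x\cdot\bar b=0 .
\]
Then for $k>\frac d2+1$, with $C=C(n,\Lambda,\lambda,k,t_1)$,
\[
\sup_{t\le t_1}\|\mathbf g(t)-\mathbf g_{ac}(t)\|_{H^{-k}}\le C\Big(\sqrt\eps+\delta\sqrt{\log(e+N_0/\delta^2)}\Big).
\]
\end{theorem}

For bounded $N_0$, the error tends to zero as $\eps,\delta\to0$ at any relative speed.

A local Maxwellian $\M_*$ with fields $(\rho_*,U_*,T_*)$ solves the compressible Euler system with adiabatic exponent $1+2/n$ exactly when
\begin{equation}\label{Euler}
\int(1,v,|v|^2)\,\Tr\M_*\,dv=0 .
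\end{equation}

\begin{theorem}[Compressible Euler limit]\label{euler}
Let $(\rho_*,U_*,T_*)$ be a Lipschitz solution of \eqref{Euler} on $[0,t_1]\times\T^d$ with $\rho_*,T_*>0$. For a solution $F$, put $\delta=\E(F_0|\M_*(0))+\eps$. Then
\[
\sup_{t\le t_1}\E(F(t)|\M_*(t))\le C\delta\exp\Big(C\sqrt{\log(e+N_0/\delta)}\Big),
\]
where $C$ depends only on $n,\Lambda,\lambda,t_1$ and the Euler solution.
\end{theorem}

The right-hand side is $\delta^{1-o(1)}$ as $\delta\to0$, even if the amplitude of $F_0$ grows like a power of $1/\delta$. So the regime of large amplitude and small entropy is stable in relative entropy, uniformly in the Knudsen number.

We now describe the proof of Theorem \ref{main}. The evolution of $\iint F^p$ contains a dissipation of size $\lambda$ and a remainder of size $\lambda^2$. The remainder has no sign, and it is \emph{linear} in $\M-F$. Young's inequality therefore leaves a growth rate $\lambda^3/\eps$. We remove this growth in two steps, both of which use the transport.

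First, we bound the variation of all macroscopic fields across one local mean free path by the dissipation. Along a free flight with little dissipation, $\log\M(v)$ is almost constant. Since $d<n$, two different velocities can share the same flight. Exchanging them for two velocities with different flights, as in a Broadwell collision \cite{Broadwell}, writes a spatial second difference of $\log\M$ as a sum of differences of small errors. A summation by parts then gives the bound. Inequalities of Korn type enter the trend to equilibrium in \cite{DV}, and a transport estimate for $\log F$ is used in \cite{Lee}. Both require pointwise bounds on the solution. Our inequality is invariant under Galilean transformations and under rescalings of density and temperature, and for this reason it needs no such bound.

Second, we show that the remainder is in fact \emph{quadratic} after integration in space and time. We freeze the Maxwellian at a reference point, integrate by parts along the flights, and average over the reference point. The linear terms cancel in this average.

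We do not treat the case $d=n$, which contains the fully three-dimensional monatomic flows. There the Maxwellians $\exp(-|v|^2-|x-tv|^2)$ change their temperature without any dissipation, and our first step breaks down. We also do not treat unbounded or degenerate collision frequencies such as $\nu=\rho$, and we do not claim a uniform $L^\infty$ bound.

Section 2 contains the $L^p$ balance and some elementary facts on Maxwellians. Section 3 proves the Korn-type inequality. In Section 4 we estimate the remainder and prove Theorem \ref{main}. The hydrodynamic limits are derived in Section 5, using an estimate on the fluxes that is proved in Appendix \ref{app}.

\section{The $L^p$ balance and basic estimates}

In Sections 2--4 we use the variables $(t/\eps,x/\eps)$. Thus $1\le\nu\le\Lambda$, and the torus has period $1/\eps$. The constants $C,c>0$ depend only on $n$ and $\Lambda$. In particular they are independent of the period and of $p\in(1,\frac32]$.

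We fix $t_1$, write $z=(t,x)$, and call $\{0\le t\le t_1\}$ the slab. Functions of $x$ are regarded as periodic functions on $\R^d$. An integral in $z$ runs over one period of the slab unless stated otherwise. When an integrand depends on two points and is invariant under their simultaneous translation by a period, either point may be the one restricted to a period.

By \eqref{class} and the bound $\rho\le C\|F\|_\infty T^{n/2}$, the fields $(\log\rho,U,\log T)$ are bounded on the slab. Hence $\M$ lies between two Gaussians there, and $F$ is bounded below by $t$ times a Gaussian. This justifies all the integrals below.

We describe a Maxwellian by its \emph{state} $X=(h,U,\theta)$:
\[
\M_X(v)=e^{h-|w|^2/2},\qquad w=\frac{v-U}{\sqrt T},\qquad T=e^\theta,\qquad \omega=e^{ph}T^{n/2}.
\]
Then $\int\M_X^p\,dv$ is comparable to $\omega$. The state of the solution at $z$ is $X(z)$, and we put $m=\log\M$. The basic quantities are
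\[
\Delta=(\M^{p/2}-F^{p/2})^2,\qquad \dd=\frac1\omega\int\Delta\,dv,\qquad
\D=\iint\Delta\,dvdz,\qquad \B=\sup_{t\le t_1}\iint F^p\,dvdx .
\]

\begin{lemma}\label{balance}
If $\lambda$ is small, there is a smooth radial function $r=r_\lambda$ on $\R^n$ such that
\begin{equation}\label{r}
\int(1,w,|w|^2)\,r\,e^{-|w|^2/2}dw=0,\qquad|r|+|\nabla r|\le C\av w^4,\qquad r\ge0\ \text{ for }|w|\ge C_0,
\end{equation}
and such that, with $R_X(v)=e^{\lambda h}r(w)$,
\begin{equation}\label{bal}
\frac1p\iint F(t_1)^p+\frac{4\lambda}{p^2}\D\le\frac1p\iint F_0^p+\lambda^2I,\qquad
I=\iint\nu(\M-F)R_{X(z)}\,dvdz .
\end{equation}
Here $C_0$ depends only on $n$. Moreover
\begin{equation}\label{omega}
\omega\le C\int F^p\,dv .
\end{equation}
\end{lemma}
\begin{proof}
Let $y=|w|^2/2$ and $r_0(y)=\lambda^{-2}(e^{-\lambda y}-1+\lambda y)$. Then
\[
\tfrac13\min\{y^2,y/\lambda\}\le r_0\le y^2/2,\qquad 0\le r_0'\le y .
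\]
Obtain $r$ by subtracting from $r_0$ its orthogonal projection onto $\operatorname{span}\{1,y\}$ in $L^2(e^{-y}dw)$. The coefficients of this projection are bounded uniformly in $\lambda$, so \eqref{r} holds for small $\lambda$.

The function $\M^\lambda-\lambda^2R_{X(z)}$ is a collision invariant. Therefore
\[
\frac1p\frac d{dt}\iint F^p=-\iint\nu(\M-F)(\M^\lambda-F^\lambda)+\lambda^2\iint\nu(\M-F)R_{X(z)} .
\]
The Cauchy--Schwarz inequality gives the Stroock--Varopoulos inequality $(\M-F)(\M^\lambda-F^\lambda)\ge4\lambda p^{-2}\Delta$, and \eqref{bal} follows.

Half of the mass of $F(z,\cdot)$ lies in $\{|w|^2\le2n\}$. H\"older's inequality gives $\rho^p\le CT^{n\lambda/2}\int F^pdv$, which is \eqref{omega}.
\end{proof}

We compare two states through the scale-invariant quantity
\[
\dist(X,X')=\min\big\{1,\ |h'-h|+|\theta'-\theta|+|U'-U|/\sqrt T\big\}.
\]
It is symmetric and satisfies the triangle inequality, both up to a constant factor. If $\dist(X,X')<1$, then $T',\omega'$ are comparable to $T,\omega$. We write $\dist(z,z')=\dist(X(z),X(z'))$, and we set $\dist(z,z')=1$ if $z'$ is outside the slab.

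\begin{lemma}\label{poly}
Let $0\le\kappa\le2$ and $P(w)=\log\M_{X'}(v)-\log\M_X(v)+\kappa(1-T/T')$, where $v=U+\sqrt Tw$. Then
\[
\min\{1,|P(w)|\}\le C\av w^2\dist(X,X'),\qquad
\dist(X,X')^2\le C\int_{|w|\le1}\min\{1,|P(w)|\}^2dw .
\]
\end{lemma}
\begin{proof}
Let $\tilde U=(U'-U)/\sqrt T$. Then $P=\alpha_0+\alpha_1\cdot w+\alpha_2|w|^2$, where
\[
\alpha_2=\frac12\Big(1-\frac T{T'}\Big),\qquad\alpha_1=\frac T{T'}\tilde U,\qquad\alpha_0=h'-h-\frac T{2T'}|\tilde U|^2+2\kappa\alpha_2 .
\]
So $\dist$ is comparable to $\min\{1,|\alpha|\}$, which gives the first bound. The integral does not increase when $P$ is multiplied by a number in $(0,1]$. It therefore suffices to prove the second bound when $|P|\le1$ on the unit ball. In that case it is the equivalence of norms on a finite-dimensional space.
\end{proof}

\section{Control of the macroscopic fields by the dissipation}

During one collision time, a typical particle travels a distance of order $\sqrt T$ relative to the bulk. We measure the variation of the state at this scale by
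\[
W=\sup_{|s|\le1}\int\omega(z)\int_{\R^d}e^{-|\zeta|^2/8}\,\dist\big(z,\,z+(s,s\bar U+\sqrt T\zeta)\big)^2d\zeta\,dz .
\]
Here $U$ and $T$ are evaluated at $z$. Clearly $W$ is finite.

\begin{proposition}\label{korn}
We have $W\le C(\D+\B)$.
\end{proposition}

We begin with a single flight. For $|s|\le1$ define
\[
\ee(z,v,s)=\min\big\{1,\ |m(z+s\hat v,v)-m(z,v)|+|\theta(z+s\hat v)-\theta(z)|\big\},
\]
and set $\ee=1$ if $z$ or $z+s\hat v$ is outside the slab.

\begin{lemma}\label{flight}
For each $|s|\le1$ we have $\displaystyle\iint\M^p\,\ee(z,v,s)^2\,dvdz\le C(\D+\B)$.
\end{lemma}
\begin{proof}
By \eqref{omega}, the flights that leave the slab contribute at most $C\B$. For the others, put $z_\tau=z+\tau\hat v$ and
\[
N=\Delta(z,v)+\Delta(z_s,v)+\Big|\int_0^s\Delta(z_\tau,v)\,d\tau\Big| .
\]
We claim that
\begin{equation}\label{line}
\M(z,v)^p\min\{1,|m(z_s,v)-m(z,v)|\}^2\le CN .
\end{equation}
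By homogeneity we may assume $\M(z,v)=1$. We may also assume that $N$ is small, since otherwise there is nothing to prove. Then $|F(z,v)-1|\le C\sqrt N$. As long as $F\in[\frac12,2]$ along the flight, we have
\[
|\Tr F|\le\Lambda|\M-F|\le C(\sqrt\Delta+\Delta).
\]
By continuity, $|F-1|\le C\sqrt N$ on the whole flight. Hence $|\M(z_s,v)-1|\le C\sqrt N$, which proves \eqref{line}. The integral of $N$ in $(z,v)$ is at most $3\D$.

It remains to treat $\theta$. Let $e_n$ be the last coordinate vector and $T=T(z)$. Since $d<n$, the three velocities $v$ and $v\pm\sqrt Te_n$ have the same flight. The second difference of $m(z_s,\cdot)-m(z,\cdot)$ at these velocities is $1-T/T(z_s)$. Hence
\[
\min\{1,|\theta(z_s)-\theta(z)|\}\le C\sum_{j=-1}^1\min\big\{1,|m(z_s,v+j\sqrt Te_n)-m(z,v+j\sqrt Te_n)|\big\}.
\]
The left-hand side does not depend on $v_n$, so it suffices to integrate its square over $|w_n|\le1$. There the three values of $\M(z,\cdot)$ are comparable, and \eqref{line} applies.
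\end{proof}

Next we reduce $W$ to purely spatial differences. For $y\in\R^d$ we write $z+y=(t,x+y)$, and we put
\[
V_R=\int\omega(z)\,R^{-d}\int_{|\zeta|\le R}\dist(z,z+\sqrt T\zeta)^2\,d\zeta\,dz .
\]

\begin{lemma}\label{chain}
We have $W\le C(V_{1/2}+\D+\B)$.
\end{lemma}
\begin{proof}
\emph{Step 1: $V_{3R/2}\le CV_R$, with $C$ independent of $R$.} Let $z'=z+y$ with $|y|\le\frac32R\sqrt T$. Let $z''=z+y''$ with $|y''-y/2|\le\frac1{10}R\sqrt T$. Then $|y''|$ and $|y-y''|$ are at most $0.85R\sqrt T$, and
\[
\dist(z,z')^2\le C\dist(z,z'')^2+C\one_{\{\dist(z,z'')\le1/10\}}\dist(z'',z')^2 .
\]
We average over $y''$ and integrate. The first term gives at most $CV_R$.

In the second term, $\omega(z)$ and $T(z)$ are comparable to $\omega(z'')$ and $T(z'')$, and $|y-y''|\le R\sqrt{T(z'')}$. For fixed $z''$ and $z'$, the point $x$ ranges over a set of measure at most $C(R\sqrt{T(z'')})^d$. Integrating in $x$ first, we see that this term also gives at most $CV_R$.

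It follows that $V_R$ grows at most polynomially along $R=\frac12(\frac32)^j$, and so
\begin{equation}\label{gauss}
\int\omega(z)\int_{\R^d}e^{-|\zeta|^2/16}\dist(z,z+\sqrt T\zeta)^2\,d\zeta\,dz\le CV_{1/2}.
\end{equation}

\emph{Step 2.} Let $z'=z+(s,s\bar U+\sqrt T\zeta)$. For $|w|\le1$ put $v=U+\sqrt Tw$ and
\[
z''=z'-s\hat v=z+\sqrt T(\zeta-s\bar w).
\]
We pass from $z$ to $z''$ at fixed time, and from $z''$ to $z'$ along a flight. Both parts of Lemma \ref{poly} give
\[
\dist(z,z')^2\le C\int_{|w|\le1}\Big(\dist(z,z'')^2+\one_{\{\dist(z,z'')<1\}}\ee(z'',v,s)^2\Big)dw .
\]
This also holds when $z'$ is outside the slab. Multiply by $\omega(z)e^{-|\zeta|^2/8}$ and integrate. The first term is controlled by \eqref{gauss}.

In the second term we replace $(\zeta,w)$ by $(x'',v)$. When $\dist(z,z'')<1$,
\[
\omega(z)e^{-|\zeta|^2/8}d\zeta\,dw\le C\M(z'',v)^p\,T(z'')^{-d/2}e^{-c|x-x''|^2/T(z'')}dx''dv .
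\]
We integrate in $x$ and apply Lemma \ref{flight}.
\end{proof}

We come to the algebraic core of the proof. Fix $v\in\R^n$ and $y\in\R^d$, and put $\tilde y=(y,0)\in\R^n$ and $\xi=|y|e_n$. The pairs $v\pm\xi$ and $v\pm\tilde y$ have the same momentum and energy, so
\begin{equation}\label{c}
f(z):=m(z,v)-\frac{|y|^2}{2T(z)}=\frac12\sum_\pm m(z,v\pm\xi)=\frac12\sum_\pm m(z,v\pm\tilde y).
\end{equation}
Both velocities of the first pair travel along $\hat v$. Those of the second pair travel along $\hat v\pm y$. Define the increments
\[
e_0(z)=f(z+\hat v)-f(z),\qquad e_\pm(z)=m(z+\hat v\pm y,\,v\pm\tilde y)-m(z,v\pm\tilde y).
\]
Expanding the right-hand side below and using the last expression in \eqref{c}, we get
\begin{equation}\label{identity}
2f(z)-f(z+y)-f(z-y)=e_0(z-\hat v)-e_0(z)+\frac12\sum_\pm\big(e_\pm(z\mp y)-e_\pm(z-\hat v)\big).
\end{equation}
The total error on the flights involved is
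\[
E(z)=\sum_\pm\Big(\ee(z,v\pm\xi,1)+\ee(z,v\pm\xi,-1)+\ee(z-\hat v,v\pm\tilde y,1)+\ee(z+\hat v,v\pm\tilde y,-1)\Big).
\]
Each of the six increments in \eqref{identity}, truncated at size $1$, is bounded by $E(z)$. For $e_0$ this uses the first pair in \eqref{c}. Moreover, passing through $z-\hat v$, we find
\begin{equation}\label{thetaE}
\min\{1,|\theta(z\pm y)-\theta(z)|\}\le E(z).
\end{equation}
In the next two lemmas, an integral without indicated variables is taken in $dy\,dv\,dz$. We put
\[
\widehat G(z)=e^{pf(z)}\,T^{-d/2}\one_{\{|y|\le\sqrt T\}},\qquad Z=\int\widehat G\,E^2 .
\]

\begin{lemma}\label{errors}
For every $\eta>0$ we have $Z\le\eta W+C_\eta(\D+\B)$.
\end{lemma}
\begin{proof}
Let $G_2(z)=\M(z,v)^pT^{-d/2}\one_{\{|y|\le2\sqrt T\}}$, so that $\widehat G\le G_2$. Let $E_1$ be the sum of the four terms of $E$ that contain $\xi$.

If $E_1\ge1$, then $E\le8E_1$. If $E_1<1$, then $z\pm\hat v$ are in the slab, and the values of $f$ and $\theta$ there differ by less than $1$ from those at $z$. In that case $\widehat G(z)\le CG_2(z\pm\hat v)$. Translating $z$ at fixed $(v,y)$, we see that $Z$ is bounded by a constant times a sum of eight integrals of the form
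\[
\int G_2(z)\,\ee(z,v+b,s)^2,\qquad b\in\{\pm\xi,\pm\tilde y\},\quad s=\pm1 .
\]
Since $|b|\le2\sqrt T$, we have $\M(z,v-b)^p\le e^{4|w|}\M(z,v)^p$. So each of these integrals is at most
\[
C\iint e^{4|w|}\M^p\,\ee(z,v,s)^2\,dvdz .
\]
By Lemma \ref{flight}, the region $|w|\le R$ contributes at most $Ce^{4R}(\D+\B)$. On $|w|>R$ we use $\ee\le C\av w^2\dist(z,z+s\hat v)$, which follows from Lemma \ref{poly}. Since $s\hat v=(s,s\bar U+\sqrt T s\bar w)$ and $|s|=1$, this region contributes at most $Ce^{-R}W$. Now take $R$ large.
\end{proof}

\begin{lemma}\label{space}
We have $V_{1/2}\le C(Z+\sqrt{ZW})$.
\end{lemma}
\begin{proof}
Let $[a]$ be the truncation of $a\in\R$ to $[-64,64]$, and let $\psi(a)=\min\{1,|a|\}\,|[a]|$. Write $f_\pm=f(z\pm y)$ and put
\[
\kappa_T(y)=T^{-d/2}\big(1-|y|/\sqrt T\big)_+,\qquad G=e^{pf}\kappa_T\le\widehat G,
\]
with $G=0$ outside the slab. We estimate from both sides the integral
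\[
J=\int G\,\big([f-f_+]+[f-f_-]\big),
\]
in terms of
\[
\Psi=\int G\,\psi(f-f_+)=\int G\,\psi(f-f_-).
\]
Restricting to $|w|\le1$ and $|y|\le\sqrt T/2$, and using Lemma \ref{poly} with $\kappa=|y|^2/2T$, we have
\begin{equation}\label{PsiV}
\Psi\ge cV_{1/2}.
\end{equation}

Call $z'=z+j\hat v+ky$, with $j,k\in\{-1,0,1\}$, a neighbor of $z$. Let $\Gamma(z)=\av w^2\sum_{z'}\dist(z,z')$, the sum being over the neighbors. The definition of $W$ gives $\int\widehat G\Gamma^2\le CW$, and so
\begin{equation}\label{CS}
\int\widehat G\,E\,\Gamma\le C\sqrt{ZW}.
\end{equation}
We also have
\begin{equation}\label{kappa}
|\kappa_T-\kappa_{T'}|\le C\min\{1,|\theta-\theta'|\}\big(T^{-d/2}\one_{\{|y|\le\sqrt T\}}+T'^{-d/2}\one_{\{|y|\le\sqrt{T'}\}}\big).
\end{equation}
Together with Lemma \ref{poly}, this shows that for every neighbor $z'$ in the slab
\begin{equation}\label{nb}
\widehat G(z)\,\big|[f(z)-f(z')]\big|\le C\widehat G(z)\Gamma(z),\qquad G(z)-G(z')\le C\widehat G(z)\Gamma(z).
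\end{equation}

\emph{Lower bound.} Translating $z$ in the second term of $J$ gives
\[
J=\int\big(G(z)-G(z+y)\big)[f-f_+].
\]
Write $g=e^{pf}$, $g'=e^{pf_+}$, $\kappa=\kappa_{T(z)}$ and $\kappa'=\kappa_{T(z+y)}$. Let $\kappa^*=\kappa$ if $g\ge g'$, and $\kappa^*=\kappa'$ otherwise. Then
\[
(g\kappa-g'\kappa')[f-f_+]=\kappa^*|g-g'|\,\big|[f-f_+]\big|+\min\{g,g'\}(\kappa-\kappa')[f-f_+].
\]
We have
\[
|g-g'|\ge\tfrac12\max\{g,g'\}\min\{1,|f-f_+|\},\qquad
\kappa^*\max\{g,g'\}\ge g\kappa-\min\{g,g'\}|\kappa-\kappa'| .
\]
So the integrand is at least
\[
\tfrac12G\,\psi(f-f_+)-\tfrac32\min\{g,g'\}\,|\kappa-\kappa'|\,\big|[f-f_+]\big| .
\]
By \eqref{kappa}, \eqref{thetaE} and \eqref{nb}, the subtracted term is at most $C(\widehat GE\Gamma)(z)+C(\widehat GE\Gamma)(z+y)$. Thus \eqref{CS} gives
\begin{equation}\label{lower}
J\ge\tfrac12\Psi-C\sqrt{ZW}.
\end{equation}

\emph{Upper bound.} Let $\tilde e_0,\tilde e_\pm$ be the truncations of $e_0,e_\pm$ to $[-1,1]$, set equal to zero if the flight has an endpoint outside the slab. Let $L(z)$ be the right-hand side of \eqref{identity} with each $e$ replaced by $\tilde e$. Then $|L|\le4$.

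Suppose $E(z)<1$. Then $L=(f-f_+)+(f-f_-)$ by \eqref{identity}. So $[f-f_+]+[f-f_-]$ has modulus at most $4$, and it equals $L$ unless one of the two differences exceeds $64$ in modulus. If instead $E(z)\ge1$, we use the trivial bound. In all cases
\[
[f-f_+]+[f-f_-]\le L+\tfrac18\big(\psi(f-f_+)+\psi(f-f_-)\big)+132E^2 .
\]
Summation by parts at fixed $(v,y)$ gives
\[
\int GL=\int\tilde e_0(z)\big(G(z+\hat v)-G(z)\big)+\frac12\sum_\pm\int\tilde e_\pm(z)\big(G(z\pm y)-G(z+\hat v)\big).
\]
Each integrand has the form $\tilde e\,(G(z_1)-G(z_2))$, where $z_1$ and $z_2$ are neighbors of each other. Both lie in the slab if $\tilde e\ne0$. The increment $\tilde e$ occurs in \eqref{identity} both at $z_1$ and at $z_2$, so $|\tilde e|\le\min\{E(z_1),E(z_2)\}$. Apply \eqref{nb} at whichever of the two points has the larger $G$, and then \eqref{CS}. This gives $|\int GL|\le C\sqrt{ZW}$, and hence
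\begin{equation}\label{upper}
J\le\tfrac14\Psi+C\big(Z+\sqrt{ZW}\big).
\end{equation}
The lemma follows from \eqref{PsiV}, \eqref{lower} and \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{korn}]
Lemmas \ref{chain} and \ref{space} give $W\le C(Z+\sqrt{ZW}+\D+\B)$. Since $W$ is finite, it follows that $W\le C(Z+\D+\B)$. We conclude by Lemma \ref{errors} with $\eta$ small.
\end{proof}

\section{Control of the remainder and uniform estimate}

\subsection{Frozen Maxwellians}
Fix a $C^2$ function $\beta$ with $0\le\beta'\le1$, such that $\beta(a)=a$ for $a\le2$ and $\beta$ is constant for $a\ge3$. Fix a smooth $\varphi\ge0$ on $\R^{1+d}$ with integral $1$, supported in $\{|s|\le1,|\zeta|\le1\}$. For a constant state $X$ and $Y=(s,y)\in\R^{1+d}$, define
\begin{align*}
\varphi_X(Y)&=T^{-d/2}\varphi\big(s,(y-s\bar U)/\sqrt T\big),\\
A(z,X)&=\nu\int R_X\,\beta'(F/\M_X)\,(\M-F)\,dv,\\
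B(z,X)&=\int\hat v\,R_X\,\M_X\,\beta(F/\M_X)\,dv,\\
H(z,Y,X)&=\varphi_X(Y)A(z,X)+\nabla\varphi_X(Y)\cdot B(z,X).
\end{align*}
Equation \eqref{BGK} gives $\operatorname{div}_zB(z,X)=A(z,X)$. So $H$ has two exact properties:
\begin{align}
\int_{\R^{1+d}}H(z,z-z',X)\,dz&=0\qquad\text{if }1\le t'\le t_1-1,\label{H1}\\
\int_{\R^{1+d}}H(z,z-z',X)\,dz'&=A(z,X).\label{H2}
\end{align}
We will use \eqref{H1} with $X=X(z')$ and \eqref{H2} with $X=X(z)$. The next lemma compares these two choices. Let
\[
Q(z)=\{(s,y):|s|\le1,\ |y-s\bar U(z)|\le C_1\sqrt{T(z)}\},
\]
where $C_1$ is a large absolute constant.

\begin{lemma}\label{frozen}
With $\omega$, $T$ and $\dd$ evaluated at $z$, the following hold:
\begin{enumerate}
\item $\nu\int(\M-F)R_{X(z)}\,dv\le A(z,X(z))+C\omega\dd$.
\item $|H(z,Y,X(z))|\le C\omega T^{-d/2}\one_{Q(z)}(Y)$.
\item If $\dist=\dist(X(z),X)<1$, then
\[
|H(z,Y,X)-H(z,Y,X(z))|\le C\omega T^{-d/2}(\dist^2+\dd)\one_{Q(z)}(Y).
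\]
\end{enumerate}
\end{lemma}
\begin{proof}
Make the substitutions $v\to U+\sqrt Tv$, $y\to s\bar U+\sqrt Ty$ and $F\to e^hF$, where $(h,U,\theta)=X(z)$. They extract the factor $\omega$ from $A$ and the factor $\omega T^{-d/2}$ from $H$. We may thus assume $X(z)=0$, that is, $\M=e^{-|v|^2/2}$. Part (2) is then clear.

(1) The difference of the two integrals is $\nu\int(1-\beta')(\M-F)r\,dv$. Its integrand is positive only where $F\ge2\M$ and $r<0$, which forces $|v|\le C_0$. There it is at most $CF\le CF^p\le C\Delta$.

(3) The states $X$ with $\dist<1$ form a bounded convex set. On this set $\M_X$ and $\M$ are bounded by a Gaussian $\mathcal G=Ce^{-|v|^2/8}$. Split $B=B_0+B_1$, where
\[
B_0(X)=\int\hat vR_X\M_X\,\beta(\M/\M_X)\,dv .
\]
The function $X'\mapsto\int\hat vR_X\M_X\beta(\M_{X'}/\M_X)\,dv$ has bounded second derivatives. Its value and its gradient at $X'=X$ are integrals $\int\hat vR_X\M_XP\,dv$, with $P$ a collision invariant. These all vanish. Indeed, $r$ is radial and satisfies \eqref{r}, so it is orthogonal to $1$, $w_i$, $w_iw_j$ and $w_i|w|^2$ for the Gaussian weight. Taking $X'=0$ gives
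\[
|B_0(X)|\le C\dist^2,\qquad B_0(0)=0 .
\]

The functions $\beta(a)$ and $\beta(a)-a\beta'(a)$ are bounded and Lipschitz. The functions $\beta'(a)$ and $a\beta''(a)$ are bounded and vanish for $a\ge3$. Hence $A$, $B_1$ and their derivatives in $X$ are bounded by
\[
C\int\av v^7\min\{|\M-F|,\mathcal G\}\,dv .
\]
Distinguishing the cases $F\le2\mathcal G$ and $F>2\mathcal G$, we find
\[
\min\{|\M-F|,\mathcal G\}\le C\mathcal G^{1-p/2}\sqrt\Delta .
\]
So that integral is at most $C\sqrt\dd$. Since $\varphi_X$ is smooth in $X$, the difference in (3) is at most $C\dist^2+C\dist\sqrt\dd$.
\end{proof}

\subsection{The remainder is quadratic}

\begin{proposition}\label{remainder}
We have $I\le C(W+\D+\B)$.
\end{proposition}
\begin{proof}
By Lemma \ref{frozen}(1) and \eqref{H2},
\[
I\le\iint H(z,z-z',X(z))\,dz'dz+C\D .
\]
If $t'\notin[1,t_1-1]$, the integrand vanishes unless $t$ is within distance $2$ of $\{0,t_1\}$. By Lemma \ref{frozen}(2) and \eqref{omega}, these pairs contribute at most $C\B$. For the other pairs we subtract \eqref{H1} with $X=X(z')$. This gives
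\begin{equation}\label{pairs}
I\le\iint_{1\le t'\le t_1-1}\big(H(z,z-z',X(z))-H(z,z-z',X(z'))\big)\,dz'dz+C(\D+\B).
\end{equation}
By Lemma \ref{frozen}(3), the pairs with $\dist(z,z')<1$ contribute at most $C(W+\D)$.

Now let $\dist(z,z')=1$, so that $\dist(z',z)\ge c$. By Lemma \ref{frozen}(2), the first term in \eqref{pairs} contributes at most $CW$. In the second term we mark with a prime the quantities attached to $X(z')$, so that $\M'=\M_{X(z')}$, and we write $\chi=\beta'(F/\M')$. We use that $F\le3\M'$ where $\chi\neq0$, and that $r\ge0$ for $|w'|\ge C_0$. We obtain
\begin{multline*}
-H(z,z-z',X(z'))\le C\omega'T'^{-d/2}\one_{Q(z')}(z-z')\\
+C\varphi_{X(z')}(z-z')\,e^{\lambda h'}\int_{|w'|\le C_0}\nu\M\chi\one_{\{\M\ge6\M'\}}\,dv .
\end{multline*}
The first term on the right again contributes at most $CW$, because $\dist(z',z)\ge c$.

The last term accounts for very large gains, and we estimate it line by line. Write
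\[
z=z_s=(t'+s,\ x'+\sqrt{T'}\zeta+s\bar v).
\]
On the support of $\varphi_{X(z')}$ we have $|s|\le1$ and $|\zeta|\le1+C_0$. So the contribution of this term is at most
\begin{equation}\label{lines}
C\int_{1\le t'\le t_1-1}\int_{|w'|\le C_0}\int_{|\zeta|\le1+C_0}N\,d\zeta\,dv\,dz',\qquad
N=e^{\lambda h'}\int_{-1}^1\big(\nu\M\chi\one_{\{\M\ge6\M'\}}\big)(z_s,v)\,ds .
\end{equation}
There are two bounds for $N$.
\begin{itemize}
\item Along the line, $\nu\M\chi=\Tr\big(\M'\beta(F/\M')\big)+\nu F\chi$. Hence $N\le Ce^{ph'}$.
\item Where the integrand is nonzero, $F\le\M/2$ and $e^{h'}\le C\M$. So $e^{\lambda h'}\M\le C\M^p\le C\Delta$, and $N\le C\int_{-1}^1\Delta(z_s,v)\,ds$.
\end{itemize}
For every $\sigma\in[-1,1]$, either $\dist(z',z_\sigma)=1$ or $\dist(z',z_\sigma)<1$. Use the first bound in the first case and the second bound in the second case, and average over $\sigma$:
\[
N\le Ce^{ph'}\int_{-1}^1\dist(z',z_\sigma)^2d\sigma+C\int_{-1}^1\int_{-1}^1\one_{\{\dist(z',z_\sigma)<1\}}\Delta(z_s,v)\,ds\,d\sigma .
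\]
Since $e^{ph'}dv=\omega'dw'$, the first term contributes at most $CW$ to \eqref{lines}.

In the second term we replace $\zeta$ by the position $x$ of $z_s$, so that $d\zeta=T'^{-d/2}dx$. Fix $s$, $\sigma$, $v$ and $z_s$. Then $t'$ and $z_\sigma$ are determined, and $T'$ is comparable to $T(z_\sigma)$. The point $x'$ lies in a fixed ball of radius $C\sqrt{T(z_\sigma)}$. So the integral of $T'^{-d/2}$ in $x'$ is bounded, and this term contributes at most $C\D$.
\end{proof}

\subsection{Proof of main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{korn} and \ref{remainder} give $I\le C(\D+\B)$. Inserting this in \eqref{bal}, we get
\[
\frac1p\iint F(t_1)^p+\Big(\frac{4\lambda}{p^2}-C\lambda^2\Big)\D\le\frac1p\iint F_0^p+C\lambda^2\B .
\]
For $\lambda\le\lambda_0$ small, the coefficient of $\D$ is positive. The inequality holds for every $t_1$, and $\B$ is nondecreasing in $t_1$. Hence
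\[
\B\le\iint F_0^p+C\lambda^2\B .
\]
Since $\B$ is finite, \eqref{Lp} follows. It is unchanged by the rescaling of $t$ and $x$. The last assertion follows from \eqref{omega}, because $\rho e^{-\lambda S}$ is comparable to $\omega$.
\end{proof}

\section{Hydrodynamic limits}

We return to the original variables. From now on, constants may also depend on $\lambda$, on $t_1$, and on the other quantities listed in each theorem. Recall that $\int\Phi(F|\M)\,dv\le D$.

\subsection{Entropy inequality for all time}
\begin{proof}[Proof of Theorem \ref{alltime}]
Let $f,g\ge0$ be functions of $(x,v)$ with bounded mass, energy and $L^p$ norm. We claim that for every $L\ge e$
\begin{equation}\label{interp}
\iint\av v\,|f\log f-g\log g|\,dvdx\le C\|f-g\|_{L^1}^{1/4}\log L+CL^{-\lambda/4}.
\end{equation}
To see this, truncate $f$ and $g$ to the interval $[L^{-1}\av v^{-2n-4},L]$. The lower truncation changes the integral by at most $CL^{-1/2}$. The upper truncation of $f$ changes it by at most
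\[
\Big(\iint\av v^2f\Big)^{1/2}\Big(\iint_{f>L}f\log^2f\Big)^{1/2}\le CL^{-\lambda/4},
\]
and likewise for $g$. On the truncated range, $a\log a$ has Lipschitz constant at most $C\av v^{1/2}\log L$. H\"older's inequality and the energy bound now give \eqref{interp}.

By Theorem \ref{main} and \eqref{omega}, estimate \eqref{interp} applies to $F^\eps(t)$ and $\M^\eps(t)$, uniformly in $t$ and $\eps$. Taking $g=0$ shows that the total entropy is bounded. So \eqref{Hthm} gives $\iint D\,dxdt\le C\eps$. By the Csisz\'ar--Kullback--Pinsker inequality,
\[
\int_0^{t_1}\|F^\eps-\M^\eps\|_{L^1}^2dt\le C\eps .
\]
Put $\mathcal R^\eps=\int\hat v\,(F^\eps\log F^\eps-\M^\eps\log\M^\eps)\,dv$. The asserted inequality is then \eqref{Hthm}. The bound on $\mathcal R^\eps$ follows from \eqref{interp} with $L=e\,\eps^{-1/\lambda}$.

The $L^p$ and energy bounds imply that $\int_O\rho^\eps dx\to0$ as $|O|\to0$, uniformly in $t$ and $\eps$. Applying \eqref{interp} with $f=\M^\eps\one_O$ and $g=0$ gives the equi-integrability.
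\end{proof}

\subsection{Acoustic and Euler limits}
In both limits we use the local entropy law in place of the local energy law. The cubic moment then never appears. Define
\[
\mathbf m(F)=\int(1,v,|v|^2)F\,dv,\qquad\mathbf f(F)=\int\big(v\otimes v\,F,\ \hat v\,F\log F\big)\,dv .
\]
On Maxwellians, $\mathbf f$ is a smooth function of $\mathbf m$. Denote its derivative at $\M_*$ by $L_*$, and put
\[
\mathbf r(F|\M_*)=\mathbf f(F)-\mathbf f(\M_*)-L_*\big(\mathbf m(F)-\mathbf m(\M_*)\big).
\]

\begin{lemma}\label{flux}
Let the state of $\M_*$ lie in a fixed compact set, and let $\eta=\int\Phi(F|\M_*)\,dv$. Then for every $K\ge1$
\[
|\mathbf r(F|\M_*)|\le C\Big(K\eta+\sqrt D+e^{-\lambda K^2/2}\int F^p\,dv\Big).
\]
\end{lemma}

The proof is in Appendix \ref{app}. Theorem \ref{main} is what controls the last term.

\begin{proof}[Proof of Theorem \ref{acoustic}]
Take $\M_*=\mu$. The H-theorem and the conservation laws give
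\[
\int\eta(t)\,dx+\int_0^t\int\nu D\,dxd\tau\le\delta^2 .
\]
Choose $K^2=\frac2\lambda\log(e+N_0/\delta^2)$, and let $c_0=-\frac n2\log(2\pi e)$. By Lemma \ref{flux} and Theorem \ref{main},
\[
\int\bar v\otimes v\,F\,dv=(1+\delta\pi_1)(\mathrm{Id}_d,0)+\delta\mathcal R_1,\qquad
\int\bar vF\log F\,dv=c_0\rho\bar U+\delta\mathcal R_2,
\]
where $\|\mathcal R_j\|_{L^1([0,t_1]\times\T^d)}\le C(K\delta+\sqrt\eps)$. We also have the exact identity
\[
\int F\log F\,dv=c_0\rho+\eta+\delta\Big(\frac{n+2}2a-\frac n2\pi_1\Big).
\]
The local laws for mass, momentum and entropy therefore read
\begin{gather*}
\partial_ta+\nabla_x\cdot\bar b=0,\qquad\partial_tb+(\nabla_x\pi_1,0)=-\nabla_x\cdot\mathcal R_1,\\
\partial_t\Big(\frac{n+2}2a-\frac n2\pi_1+\frac\eta\delta\Big)=-\nabla_x\cdot\mathcal R_2-\frac{\nu D}\delta .
\end{gather*}
Here $\eta/\delta$ has norm at most $\delta$ in $L^\infty_tL^1_x$, and $\nu D/\delta$ has norm at most $\delta$ in $L^1_{t,x}$. So $\mathbf g$ solves the acoustic system up to these errors.

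Test the equations against the solution of the backward adjoint system with final value $\phi\in H^k$. That system is symmetrizable and has constant coefficients, and $k>\frac d2+1$. Hence the $C^1_{t,x}$ norm of the test function is at most $C\|\phi\|_{H^k}$. We obtain
\[
|\langle\mathbf g(t)-\mathbf g_{ac}(t),\phi\rangle|\le C(K\delta+\sqrt\eps)\|\phi\|_{H^k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{euler}]
As in the relative energy method for fluids \cite{Dafermos,FN}, we weight the relative entropy by the temperature:
\[
\mathcal H(t)=\iint T_*\,\Phi(F|\M_*)\,dvdx .
\]
This is comparable to $\E(F|\M_*)$. From \eqref{BGK},
\begin{gather*}
\mathcal H'+\int\nu T_*D\,dx=\int\Xi(F)\,dx,\\
\Xi(F)=\int\Big(\Phi(F|\M_*)\,\Tr T_*-T_*(F-\M_*)\,\Tr\log\M_*\Big)dv .
\end{gather*}
The terms of the integrand of $\Xi$ that contain $F$ are
\[
(F\log F-F)\,\Tr T_*-F\,\Tr(T_*\log\M_*).
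\]
The coefficient of $|v|^2$ in $T_*\log\M_*$ is constant. So $\Tr(T_*\log\M_*)$ is a polynomial of degree two in $v$. Thus $\Xi(F)$ is an affine function of $\mathbf m(F)$ and $\mathbf f(F)$, with bounded coefficients.

By \eqref{Euler}, the restriction of $\Xi$ to Maxwellians vanishes at $\M_*$ together with its derivative. It follows that $\Xi(F)$ is a bounded linear function of $\mathbf r(F|\M_*)$. Lemma \ref{flux} and Theorem \ref{main} give
\[
\mathcal H'+\frac c\eps\int D\,dx\le CK\mathcal H+C\int\sqrt D\,dx+CN_0e^{-\lambda K^2/2}.
\]
Choose $K^2=\frac2\lambda\log(e+N_0/\delta)$ and apply Young's inequality. Then $\mathcal H'\le CK\mathcal H+C\delta$, and Gr\"onwall's lemma completes the proof.
\end{proof}

\appendix
\section{Estimate of the fluxes}\label{app}

\begin{proof}[Proof of Lemma \ref{flux}]
We first record three bounds.

Young's inequality $ab\le a\log a-a+e^b$ shows that, for any Maxwellian $\M_X$ and $0<\sigma\le1$,
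\begin{equation}\label{young}
\sigma|w|^2F\le\Phi(F|\M_X)+\M_Xe^{\sigma|w|^2}.
\end{equation}
With $\M_X=\M_*$ and $\sigma=\frac14$, this gives $\int\av v^2F\,dv\le C(1+\eta)$.

Fix $\ell\ge1$ so large that $e^\ell\ge8\M_X$ for all states $X$ in a neighborhood of the compact set. On $\{F>e^\ell\}$ we have $F(\av v^2+\log F)\le C\Phi(F|\M_*)$. If $\log F\le K^2$, then $\av v\log F\le K(\av v^2+\log F)$. Otherwise $\av v\log F\le\av v^2+\log^2F$ and $F\log^2F\le Ce^{-\lambda K^2/2}F^p$. Hence
\begin{equation}\label{high}
\int_{F>e^\ell}\av v\,F\log F\,dv\le CK\eta+Ce^{-\lambda K^2/2}\int F^p\,dv .
\end{equation}

On $\{F\le e^\ell\}$ we distinguish $F\ge e^{-\av v}$ from $F<e^{-\av v}$, and we find
\begin{equation}\label{low}
\av v\,F|\log F|\le C\av v^2F+C\av v\,e^{-\av v/4}\sqrt F .
\end{equation}

Let $\eta_0>0$ be small. If $\eta\ge\eta_0$, these three bounds control every term of $\mathbf r$ separately, and the lemma follows.

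Suppose now that $\eta<\eta_0$. We have
\[
\eta=\eta_1+\int\Phi(\M|\M_*)\,dv,\qquad\eta_1=\int\Phi(F|\M)\,dv\le\min\{D,\eta_0\}.
\]
The entropy of a Maxwellian is a smooth function of $\mathbf m$ with positive definite Hessian. So $\M$ is close to $\M_*$, and $|\mathbf m(F)-\mathbf m(\M_*)|^2\le C\eta$. Taylor's formula gives $|\mathbf r(\M|\M_*)|\le C\eta$. It remains to estimate
\[
\mathbf r(F|\M_*)-\mathbf r(\M|\M_*)=\mathbf f(F)-\mathbf f(\M).
\]

On $\{F\le2\M\}$, the integrand is bounded by $C\av v^3|F-\M|$, and $(F-\M)^2\le C\M\,\Phi(F|\M)$. This region contributes at most $C\sqrt{\eta_1}$.

On $\{F>2\M\}$ we have $F\le C\Phi(F|\M)$, so the mass of $F$ in this region is at most $C\eta_1$. Since $\M\le\sqrt{\M F}$ there, the Cauchy--Schwarz inequality gives
\[
\int_{F>2\M}\M\,\big(\av v^3+e^{|w|^2/8}\big)\,dv\le C\sqrt{\eta_1}.
\]
This controls the terms containing $\M$. Together with \eqref{young} for $\M_X=\M$ and $\sigma=\frac18$, it also gives
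\[
\int_{F>2\M}\av v^2F\,dv\le C\sqrt{\eta_1}.
\]
By \eqref{low}, the term $\hat vF\log F$ contributes at most $C\sqrt{\eta_1}$ on $\{2\M<F\le e^\ell\}$. On $\{F>e^\ell\}$ it is controlled by \eqref{high}. Since $\eta_1\le D$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alves} N. J. Alves, \emph{From nonisothermal BGK to Euler Maxwellians via relative entropy}, arXiv:2603.25487 (2026).

\bibitem{ALPP} P. Andries, P. Le Tallec, J.-P. Perlat and B. Perthame, \emph{The Gaussian-BGK model of Boltzmann equation with small Prandtl number}, Eur. J. Mech. B Fluids \textbf{19} (2000), 813--830.

\bibitem{BKLY} G.-C. Bae, G. Ko, D. Lee and S.-B. Yun, \emph{Large amplitude problem of BGK model: Relaxation to quadratic nonlinearity}, arXiv:2301.09857 (2023).

\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, \emph{The acoustic limit for the Boltzmann equation}, Arch. Ration. Mech. Anal. \textbf{153} (2000), 177--204.

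\bibitem{BV} F. Berthelin and A. Vasseur, \emph{From kinetic equations to multidimensional isentropic gas dynamics before shocks}, SIAM J. Math. Anal. \textbf{36} (2005), 1807--1835.

\bibitem{BGK} P. L. Bhatnagar, E. P. Gross and M. Krook, \emph{A model for collision processes in gases. I}, Phys. Rev. \textbf{94} (1954), 511--525.

\bibitem{BF} J. B\v rezina and E. Feireisl, \emph{Measure-valued solutions to the complete Euler system}, J. Math. Soc. Japan \textbf{70} (2018), 1227--1245.

\bibitem{Broadwell} J. E. Broadwell, \emph{Shock structure in a simple discrete velocity gas}, Phys. Fluids \textbf{7} (1964), 1243--1247.

\bibitem{Caflisch} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 651--666.

\bibitem{Dafermos} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. \textbf{70} (1979), 167--179.

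\bibitem{DV} L. Desvillettes and C. Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. \textbf{159} (2005), 245--316.

\bibitem{DHWY} R. Duan, F. Huang, Y. Wang and T. Yang, \emph{Global well-posedness of the Boltzmann equation with large amplitude initial data}, Arch. Ration. Mech. Anal. \textbf{225} (2017), 375--424.

\bibitem{FN} E. Feireisl and A. Novotn\'y, \emph{Weak-strong uniqueness property for the full Navier--Stokes--Fourier system}, Arch. Ration. Mech. Anal. \textbf{204} (2012), 683--706.

\bibitem{GL} F. Golse and C. D. Levermore, \emph{Stokes--Fourier and acoustic limits for the Boltzmann equation: convergence proofs}, Comm. Pure Appl. Math. \textbf{55} (2002), 336--393.

\bibitem{GJJ} Y. Guo, J. Jang and N. Jiang, \emph{Acoustic limit for the Boltzmann equation in optimal scaling}, Comm. Pure Appl. Math. \textbf{63} (2010), 337--361.

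\bibitem{Harten} A. Harten, \emph{On the symmetric form of systems of conservation laws with entropy}, J. Comput. Phys. \textbf{49} (1983), 151--164.

\bibitem{HFM} T. J. R. Hughes, L. P. Franca and M. Mallet, \emph{A new finite element formulation for computational fluid dynamics. I}, Comput. Methods Appl. Mech. Engrg. \textbf{54} (1986), 223--234.

\bibitem{JLM} N. Jiang, C. D. Levermore and N. Masmoudi, \emph{Remarks on the acoustic limit for the Boltzmann equation}, Comm. Partial Differential Equations \textbf{35} (2010), 1590--1609.

\bibitem{Lee} D. Lee, \emph{Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations}, arXiv:2611.23902 (2026).

\bibitem{Perthame} B. Perthame, \emph{Global existence to the BGK model of Boltzmann equation}, J. Differential Equations \textbf{82} (1989), 191--205.

\bibitem{PP} B. Perthame and M. Pulvirenti, \emph{Weighted $L^\infty$ bounds and uniqueness for the Boltzmann BGK model}, Arch. Rational Mech. Anal. \textbf{125} (1993), 289--295.

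\bibitem{SR} L. Saint-Raymond, \emph{Hydrodynamic limits of the Boltzmann equation}, Lecture Notes in Mathematics, vol. 1971, Springer, 2009.

\bibitem{Tadmor} E. Tadmor, \emph{A minimum entropy principle in the gas dynamics equations}, Appl. Numer. Math. \textbf{2} (1986), 211--219.

\bibitem{Yun} S.-B. Yun, \emph{Cauchy problem for the Boltzmann-BGK model near a global Maxwellian}, J. Math. Phys. \textbf{51} (2010), 123514.

\bibitem{ZH} X. Zhang and S. Hu, \emph{$L^p$ solutions to the Cauchy problem of the BGK equation}, J. Math. Phys. \textbf{48} (2007), 113304.

\end{thebibliography}
\end{document}
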